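\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{cor}{Corollary} \newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent {\sc Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\gap}{\mathrm{gap}}

\begin{document}

\begin{center} {\Large A Phase Transition in the Mixing Time of Clumpy Riffle Shuffles} \end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract} In a clumpy riffle shuffle, each card falls from the same hand as the previous card with probability $p \geq 1/2$. We prove that $(1+o(1))\max(2\log_2 n,\log_{1/p}n)$ such shuffles mix $n$ cards, and that there is a cutoff at $\log_{1/p}n$ if and only if $p \geq 1/\sqrt2$. For the remaining $p$ the mixing time is determined to within a factor of $4/3$. The main tool is a general criterion for a measure on the symmetric group to be close to uniform. \end{abstract}

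Keywords: Card shuffling, cutoff, global function, Jucys--Murphy element.

\section{Introduction}

A riffle shuffle of $n$ cards is recorded by a word of length $n$ in the letters $0,1$, which tells which hand dropped each card. To invert the shuffle, write the word along the deck and move the cards marked $0$ to the top, keeping both piles in order. In the Gilbert--Shannon--Reeds (GSR) model the letters are independent and fair. Many people, however, drop cards in clumps. The usual model for this (\cite{D}, \cite{JM}) lets the word be a Markov chain: the first letter is fair, and each later letter repeats its predecessor with probability $p$. For $1/2 \leq p<1$ we call this a clumpy shuffle. Let $d_n(t)$ be the total variation distance to uniform after $t$ independent shuffles. It is the same for shuffles and their inverses, and we work with the inverses.

Shuffles with independent letters are well understood. Bayer and Diaconis \cite{BD} found the cutoff at $\frac32\log_2 n$ for GSR shuffles. Fulman \cite{F} used symmetric functions to obtain the cycle structure and RSK shape of a large family of such shuffles, and bounded their convergence rate by a strong uniform time. Following work of Lalley \cite{La}, Sellke \cite{Se} proved cutoff for biased cuts, and Sellke, Shi and Wang \cite{SSW} treated general cuts. These arguments all use the fact that the letters are exchangeable, so that several shuffles combine into one. The paper \cite{SSW} names dependent interleavings, and clumpy shuffles in particular, as the main remaining challenge. The best bound we know of in the literature is $O(\log^4 n)$, due to Jonasson and Morris \cite{JM}. Jiang \cite{Ji} gives a recent account, with lower bounds coming from adjacent cards which never separate. For the related Thorp shuffle on $2^d$ cards, the order $\log n$ was recently obtained in \cite{O}.

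Our main results are Theorems \ref{upper} and \ref{lower}. They say that for fixed $1/2 \leq p<1$ and $\epsilon>0$,
\begin{eqnarray*}
d_n(t) \to 0 & \mbox{if} & t \geq (1+\epsilon)\max\left(\log_{1/p}n,\ 2\log_2 n\right),\\
d_n(t) \to 1 & \mbox{if} & t \leq (1-\epsilon)\max\left(\log_{1/p}n,\ \log_2 n+\tfrac12\log_{1/p}n\right).
\end{eqnarray*}
The last pair of initially adjacent cards separates at about time $\log_{1/p}n$. Thus the whole deck has a cutoff at that time exactly when $p \geq 1/\sqrt2$. For all smaller $p$, about $2\log_2 n$ shuffles suffice, and the two bounds differ by a factor of at most $4/3$. We do not prove cutoff for $1/2<p<1/\sqrt2$.

Section \ref{background} fixes notation. Section \ref{criterion} proves a criterion which makes no mention of shuffling. It says that a measure on $S_n$ is close to uniform if a typical transposition changes it very little, and if it has nearly the right expectation for ``global'' polynomials of degree $n^{1-\delta}$. (For other results relating low degree moments to total variation, see \cite{HK}.)

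Sections \ref{blocks}--\ref{counting} check the second hypothesis. Section \ref{blocks} conditions on coarse data, after which cards move independently except when they are close together. Section \ref{cancel} shows that a card which stays alone for a long time produces cancellation, and Section \ref{counting} counts the ways in which cards can avoid being alone. Section \ref{cavity} checks the first hypothesis by removing two cards from the deck and putting them back along new paths. Section \ref{rates} deduces the upper bound and proves the lower bounds.

\section{Background} \label{background}

The letters $c,C$ denote positive constants depending only on fixed parameters, and $n$ is large. A factor $n^{o(k)}$ is at most $n^{\eta_n k}$, where $\eta_n \to 0$ does not depend on $k$. We write $(N)_s=N(N-1)\cdots(N-s+1)$.

A {\it matching} $\phi$ of size $|\phi|$ is an injection from a $|\phi|$-subset of $[n]$ to $[n]$, and $1_\phi$ is the indicator of $\{\pi \in S_n: \pi \supset \phi\}$. For functions on $S_n$, the expectation $E$ and the norms $\|\cdot\|_r$ refer to the uniform distribution, and $\|\cdot\|_{r,\phi}$ refers to the uniform distribution conditioned on $\pi \supset \phi$. A function has {\it degree} at most $k$ if it is in the span of the $1_\phi$ with $|\phi| \leq k$. This span is the sum of the isotypic components indexed by partitions with $\lambda_1 \geq n-k$. Let $\Pi_k$ be the orthogonal projection onto it, and let $H^{=k}=(\Pi_k-\Pi_{k-1})H$.

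For $k \leq n/2$, let $W_k$ be the space of functions on $[n]^k$ which vanish on tuples with a repeated entry and whose sum over any one coordinate is zero. Its irreducible constituents are those with $\lambda_1=n-k$. Hence
\[ H^{=k}=\sum_{|\psi|=k}\widehat H_k(\psi)1_\psi , \]
where, writing $\psi$ as a pair of tuples $x \mapsto y$, the coefficient $\widehat H_k(x,y)$ lies in $W_k$ as a function of either tuple.

Given a tuple $x$ with distinct entries, let $x'$ be a uniform tuple of $k$ distinct points outside $x$. Let $x^S$ be $x$ with $x_i$ replaced by $x_i'$ for $i \in S$. For $v \in W_k$, summing a coordinate over the points outside $x$ gives minus its sum over the points of $x$. Therefore
\begin{equation} \label{z}
E_{x'}\sum_{S \subset [k]}(-1)^{|S|}v(x^S)=(zv)(x), \qquad z=\sum_{S \subset [k]}\frac{1}{(n-k)_{|S|}}\sum_{\sigma \in Sym(S)}\sigma ,
\end{equation}
where $\sigma$ permutes coordinates. On the irreducible representation $\nu$ of $S_k$, the central element $z$ acts by $H^*(n-k)$, where $H^*(N)=\sum_s h_s^*(\nu)/(N)_s$ is the generating series of the shifted complete symmetric functions. Okounkov and Olshanski \cite[Sections 8 and 12]{OO} prove that $H^*(N)E^*(-N-1)=1$, where $E^*(N)=\sum_s e_s^*(\nu)/(N)_s$. Thus
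\begin{equation} \label{zinv}
z^{-1}=\sum_{S \subset [k]}\frac{1}{(k-n-1)_{|S|}}\sum_{\sigma \in Sym(S)}\mathrm{sgn}(\sigma)\,\sigma .
\end{equation}

We use four further standard facts.
\begin{enumerate}
\item The Jucys--Murphy element $\sum_{b<a}(b\ a)$ acts on the Young basis vector of a standard tableau by the content of the box containing $a$.
\item (Bonami \cite{Bon}) A polynomial of degree $k$ in independent fair signs has $L^q$ norm at most $q^{k/2}$ times its $L^2$ norm, for $q \geq 2$.
\item (Stein \cite[Chapter III]{St}) A symmetric Markov semigroup $e^{-\zeta A}$ is a contraction on $L^r$ for $|\arg \zeta| < \frac{\pi}{2}(1-|1-2/r|)$.
\item (Loomis and Whitney \cite{LW}) If three events in a product of three probability spaces each ignore a different factor, the probability of their intersection is at most the square root of the product of their probabilities.
\end{enumerate}

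\section{A Criterion for Mixing} \label{criterion}

Fix $0<\delta<1$ and put $K=\lfloor n^{1-\delta}\rfloor$, $q=2\lceil \log^3 n\rceil$ and $q'=q/(q-1)$. Call $H$ {\it global} if $\|H\|_{q',\phi} \leq (\log n)^{3(1+|\phi|)}$ whenever $|\phi| \leq 2K$. For a function $G$ on matchings of size $k$ put
\[ N_\phi(G)^2=\sum_{\psi \supset \phi}n^{-|\psi \setminus \phi|}G(\psi)^2, \qquad \|G\|_*=\max_\phi N_\phi(G). \]
Global functions on $S_n$ were studied by Filmus, Kindler, Lifshitz and Minzer \cite{FKLM} and by Keevash and Lifshitz \cite{KL}. Lemma \ref{coef} is a variant of their level $d$ inequalities, with a direct proof.

\begin{lemma} \label{coef} For $1 \leq k \leq 2K$, $\ \|\widehat H_k\|_* \leq (Cq)^k\max_{|\phi| \leq k}\|H\|_{q',\phi}$. \end{lemma}

\begin{proof} For $\psi=(x,y)$, let $\pi \supset \psi$ be uniform, let $x'$ be as in (\ref{z}), and let $\tau_T=\prod_{i \in T}(x_i\ x_i')$. Define
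\[ G(\psi)=E\sum_{T \subset [k]}(-1)^{|T|}H(\pi\tau_T). \]
The parts of $H$ of degree above $k$ have conditional mean zero, and those of degree below $k$ are killed by the alternating sum. For $H^{=k}$ the sum equals $\sum_{S,T}(-1)^{|S|+|T|}\widehat H_k(x^S,y^T)$ with $y'=\pi x'$. So $G=z^2\widehat H_k$.

Let $M_s$ be the symmetric Markov kernel which picks $s$ random pairs of a matching and rematches them at random. From $\psi'$ with $|\phi \setminus \psi'|=a$, it reaches a matching containing $\phi$ with probability at most $1/(k)_a$, and only if $a \leq s$. Splitting according to $\phi \cap \psi'$ gives $N_\phi(M_sG)^2 \leq 2^k(en/k)^s\|G\|_*^2$. By (\ref{zinv}), $|z^{-1}G| \leq \sum_s(2k/n)^sM_s|G|$. Hence $z^{-1}$ has norm at most $C^k$ for $\|\cdot\|_*$, and it is enough to bound $N=\|G\|_*$.

Choose $\phi$ with $N_\phi(G)=N$, and let $B$ be its domain. Let $\pi \supset \phi$ be uniform. Independently choose $\lfloor n/2\rfloor$ disjoint ordered pairs of points, uniformly subject to each point of $B$ being a first entry. Let $F$ be the set of the other first entries, and let $\tau_T$ now transpose the pairs with first entry in $T$. A given set $A$ of $k-|B|$ points outside $B$ lies in $F$ with probability at least $3^{-k}$. Therefore
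\[ 3^{-k}N^2 \leq E\sum_{A \subset F}G(\phi \cup \pi|_A)\sum_{T \subset A \cup B}(-1)^{|T|}H(\pi\tau_T)=E\Big[Z(\pi)\sum_{T \subset B}(-1)^{|T|}H(\pi\tau_T)\Big], \]
where $Z(\pi)=\sum_{A \subset F}\sum_{T \subset A}(-1)^{|T|}G(\phi \cup (\pi\tau_T)|_A)$. By H\"older's inequality the right side is at most $2^k\|Z\|_{q,\phi}\max_{|\phi'| \leq k}\|H\|_{q',\phi'}$.

Replacing $\pi$ by $\pi\tau_R$ with $R \subset F$ multiplies the $A$ term of $Z$ by $(-1)^{|R \cap A|}$. Apply Bonami's inequality in a uniform $R$. This gives $\|Z\|_{q,\phi}^2 \leq (4q)^k\|Y\|_{q/2,\phi}$, where $Y=\sum_{\psi \supset \phi}G(\psi)^21_\psi$. If $\chi \supset \phi$ and $|\chi| \leq qk$, splitting according to $\psi \cap \chi$ gives $E[Y \mid \pi \supset \chi] \leq (2eq)^kN^2$. Expanding $Y^{q/2}$ one factor at a time shows that $\|Y\|_{q/2,\phi} \leq (2eq)^kN^2$. The lemma follows. \end{proof}

Let the group algebra act by right translation, and let the {\it mass} of an element be the sum of the absolute values of its coefficients. Put $\|g\|_{(j)}=\max_{|\phi|=j}\|g\|_{2,\phi}$. Then $\|g\|_2 \leq \|g\|_{(j)} \leq n^{j/2}\|g\|_2$, and an element multiplies $\|g\|_{(j)}$ by at most its mass. The series in the next proof is borrowed from Sherstov \cite{Sh}.

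\begin{lemma} \label{proj} For $j \leq 2K$, $\ \|\Pi_Kg\|_{(j)} \leq C^j\|g\|_{(j)}$. \end{lemma}

\begin{proof} By symmetry let $\phi$ have domain $B=\{n-j+1,\dots,n\}$, with $j \geq 1$. Let $P_a$ project onto the tableaux with $a$ in the first row, and let $\Pi_i'$ be the degree projections of $S_{n-j}$. Then
\[ \Pi_K=\sum_{S \subset B}\Pi'_{K-|S|}\prod_{a \in S}(1-P_a)\prod_{a \in B \setminus S}P_a . \]
The element $Y_a=\frac{1}{a-1}\sum_{b<a}(b\ a)$ has mass $1$. On the range of $\Pi_K'$ it is within $CK/n$ of $P_a$, so there
\[ P_a=Y_a+\tfrac12(2Y_a-1)\sum_{d \geq 1}\binom{2d}{d}\big(Y_a(1-Y_a)\big)^d . \]
The term of order $d$ has mass at most $2\cdot8^d$, and norm at most $2(CK/n)^d$ on this range. Expand the products and keep the terms of total order at most $C'j$. If $C'$ is large in terms of $\delta$, the discarded terms have $L^2$ operator norm at most $n^{-j}$. The terms kept have mass at most $C^j$, and $\Pi_i'$ is a contraction for $\|\cdot\|_{2,\phi}$. \end{proof}

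\begin{lemma} \label{smooth} Let $r=2+\log^{-2}n$. Let $T$ be the Markov operator which applies a Poisson$(n/K)$ number of random transpositions. For every fixed integer $m \geq 2$ there is an $L^2$ contraction $V$, with values in the functions of degree at most $K$, such that
\[ \|Vg\|_r \leq C\|g\|_r, \quad \|g-Vg\|_r \leq CK^{1/m}\|g-Tg\|_r+o(\|g\|_r), \quad \|Vg\|_{(j)} \leq C^j\|g\|_{(j)} \]
for all $j \leq 2K$. \end{lemma}

\begin{proof} Put $A=1-T$, $V_0=\exp(-KA^m)$ and $V=\Pi_KV_0$. By Stein's theorem, $\|(\zeta-A)^{-1}\|_{r \to r} \leq C/|\zeta|$ on the rays $\arg\zeta=\pm\pi/4m$. By Cauchy's formula, $\varphi(K^{1/m}A)$ is then bounded on $L^r$ whenever $\varphi$ is analytic and $O(\min(|\zeta|,|\zeta|^{-1}))$ in the sector between them. Taking $\varphi=e^{-\zeta^m}-(1+\zeta)^{-1}$ and $\varphi=(1-e^{-\zeta^m})/\zeta$ gives the first two bounds for $V_0$.

The average transposition has eigenvalue at most $(\lambda_1-1)/(n-1)$ on the component $\lambda$. So $T \leq e^{-1}$ in degrees above $K$, and $V_0-V$ has $L^2$ norm at most $e^{-cK}$. Its $L^\infty$ norm is at most $n^{CK}$. By the Riesz--Thorin theorem its $L^r$ norm tends to $0$.

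For the last bound fix $\phi$ of size $j$. Write $T=T_0T_1$, where $T_0$ uses the transpositions avoiding the domain of $\phi$ and $T_1$ uses the others. These commute, and $1-T_1$ has mass $O(j/K)$. Hence $V_0$ is $\exp(-K(1-T_0)^m)$ times an element of mass at most $C^j$. The first factor is a contraction for $\|\cdot\|_{2,\phi}$. Now use Lemma \ref{proj}. \end{proof}

\begin{theorem} \label{crit} Let $f=f_n$ be probability densities on $S_n$. Suppose that
\begin{enumerate}
\item the average of $E|f(\pi\tau)-f(\pi)|$ over transpositions $\tau$ is at most $n^{-2\delta}$;
\item $E[fH]-E[H] \to 0$ uniformly over global $H$ of degree at most $2K$.
\end{enumerate}
Then $\|f-1\|_1 \to 0$. \end{theorem}

\begin{proof} Let $\mu$ be the measure with density $f$. We first make $\mu$ spread, in the sense of \cite{ALWZ}. Start with $\mathcal B=\emptyset$. As long as some $\phi$ with $|\phi| \leq 2K$ has $\mu(\{\pi \supset \phi\}\setminus\mathcal B)>(\log n/n)^{|\phi|}$, add $\{\pi \supset \phi\}$ to $\mathcal B$. The chosen matchings are nonempty and satisfy $\sum(4/n)^{|\phi|} \leq 4/\log n$.

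Among families of matchings of size at most $2K$ which cover $\mathcal B$, let $\mathcal G$ minimize this sum. The members containing a given $\psi$ could be replaced by $\psi$, so
\[ \sum_{\phi \in \mathcal G,\ \phi \supset \psi}(4/n)^{|\phi \setminus \psi|} \leq 1 . \]
For $H=\sum_{\phi \in \mathcal G}1_\phi$ this gives $E[H \mid \pi \supset \chi] \leq 2^{|\chi|}$ when $|\chi| \leq 4K$, and then $E[H^2 \mid \pi \supset \psi] \leq 4^{|\psi|}$ when $|\psi| \leq 2K$. So $H$ is global, and $\mu(\mathcal B) \leq E[fH]=E[H]+o(1)=o(1)$.

Take $m>3/\delta$ in Lemma \ref{smooth}. Put $g=f^{1/r}$ and $h=V(g1_{\mathcal B^c})$. Since $|a^{1/r}-b^{1/r}|^r \leq |a-b|$, the first hypothesis gives $\|g-Tg\|_r^r \leq 2n^{-\delta}$. Also $\|g1_{\mathcal B}\|_r \to 0$. Thus
\[ \|h-g\|_r \to 0, \qquad \|h\|_2 \leq 1, \qquad \|h\|_{2,\phi} \leq (C\log n)^{|\phi|} \quad (|\phi| \leq 2K). \]
Interpolate the last bound with $\|h\|_{r,\phi} \leq 2n^{|\phi|}$. The exponent $2q'$ gives the latter a weight $O(1/\log n)$, so $h^2$ is global. By the second hypothesis $E[fh^2] \leq 1+o(1)$.

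Since $E[f|h/g-1|^r] \to 0$, the ratio $h/g$ tends to $1$ in $\mu$-probability. As $h^2 \geq 0$, it follows that $E[f\min(f,2)] \leq 1+o(1)$. But $f\min(f,2)-2f+1=\min((f-1)^2,1)$. So $f \to 1$ in probability, and hence in $L^1$. \end{proof}

\section{Blocks and Binary Strings} \label{blocks}

We return to shuffles. Put $\rho=2p-1$, $L=\lceil\log_2 n\rceil$ and $\ell=\lceil\exp(\log^{2/3}n)\rceil^2$. The number of steps is always $t=O(\log n)$, and step $s$ leads from time $s-1$ to time $s$.

Extend the word of each step to a stationary chain on $0,\dots,n+1$. Cut it at $0$, at $n+1$, and at the {\it interior cuts} $o,o+\ell,o+2\ell,\ldots \leq n+1-\ell$. Here $o$ is uniform in $[\ell,2\ell)$ and independent for each step. A {\it block} is the closed interval between consecutive cuts. The {\it environment} $\omega$ records the cuts, the letters at the cuts, and the number of occurrences of $00,01,10,11$ in each block. Given $\omega$, the blocks are independent and uniform on the words with these data. The move of a card depends only on $\omega$ and the word in its block.

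A block is {\it regular} if in each of its subwords, of length $d$ say, the four counts are within $\sqrt d\log^2 n$ of their means. By Azuma's inequality all blocks are regular except with probability $e^{-c\log^4n}$. Let $P_\omega$ be the law given $\omega$ and given that all blocks are regular. Under it the blocks are still independent. We will impose three conditions on $\omega$, each failing with probability smaller than any power of $n$, and call $\omega$ {\it good} if they hold. The first is that, given $\omega$, all blocks are regular except with probability $e^{-\log^3n}$.

Let $Q_s^0$ be the transition matrix of one card at step $s$ under $P_\omega$. Let $\mathsf S$ be the matrix which averages over the first $\sqrt\ell$ positions, averages over the last $\sqrt\ell$ positions, and fixes the others. Put $Q_s=\mathsf SQ_s^0$. These matrices are doubly stochastic. A card makes a {\it real} move if it follows the actual word, and a {\it ghost} move if it moves by $Q_s$ independently of everything else. In both cases it receives a letter.

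Define $\Phi_{s,a}$ on $[0,n]$ as follows. At $0$, at $n$ and at the interior cuts, $\Phi_{s,a}(x)$ is the number of letters $a$ in $[1,x]$, plus the total number of zeros in $[1,n]$ if $a=1$. In between it is linear. Its slopes are $\frac12+O(\ell^{-1/2}\log^2n)$, and a card at $x$ with letter $a$ moves to $\Phi_{s,a}(x)+O(\sqrt\ell\log^2n)$. So a card always stays within $O(\sqrt\ell\log^2n)$ of the {\it orbit} of its starting point under the maps given by its letters.

Call a step {\it bad} for an orbit if the orbit is then within $\ell^{2/3}$ of an interior cut. Given the past, this has probability $O(\ell^{-1/3})$. There are polynomially many orbits, counting all starting times. So we may take as the second condition that every orbit has at most $\sqrt{\log n}$ bad steps.

The {\it string} of a card has $L+t$ binary digits. The first $L$ are those of $\lfloor 2^L(x-1)/n\rfloor$, lowest first, where $x$ is its initial position. The other $t$ are its letters in order. Its {\it window} at time $s$ is the set of places $(s,s+L]$, and $Z_s$ is the integer written there, lowest digit first. The places $(L,t]$, which lie in neither the first nor the last window, are {\it hidden}.

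Define $\theta_0(x)=2^Lx/n$ and $\theta_s(\Phi_{s,a}(x))=(\theta_{s-1}(x)+a2^L)/2$. Then $\theta_s$ is an increasing bijection from $[0,n]$ to $[0,2^L]$ with slopes in $[1-o(1),2+o(1)]$. The position $X_s$ of a card satisfies
\[ |\theta_s(X_s)-Z_s|=o(\ell). \]
In particular $X_s$ and $Z_s$ determine each other up to $n^{o(1)}$ possibilities.

Two strings {\it meet} at time $s$ if $|Z_s-Z_s'| \leq 10\ell$. The two constant strings are the {\it walls}. Cards within distance $2\ell$ meet, and so cards in the same block meet. A card in the first or last block meets a wall. Conversely, cards which meet are within distance $12\ell$. If two strings meet at time $s$, then
\begin{equation} \label{back}
Z_{s-i} \mbox{ and } Z'_{s-i} \mbox{ are within } 2^i(10\ell+1) \mbox{ of each other modulo } 2^L .
\end{equation}
Strings which meet keep meeting while their letters agree. After their letters differ, (\ref{back}) keeps them apart for $L-o(L)$ steps. So the meeting times of two strings form a bounded number of intervals.

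A {\it path} lists the positions and letters of a card and the type, real or ghost, of each move. We allow $O(\sqrt L)$ changes of type, so that there are $n^{o(1)}$ sequences of types. A {\it system} $\Gamma$ is a tuple of paths. Its weight $w(\Gamma)$ is the $P_\omega$-probability that cards with these starting points and types follow these paths. We set $w(\Gamma)=0$ if two real moves start from the same position at the same time. A step at whose start a card meets no other card and no wall contributes a separate factor $Q_s$ to the weight, whatever its type.

Let $\Sigma(\Gamma)$ be the product of $1+\rho^d$ over all steps and all pairs of consecutive real cards in a block, where $d$ is their distance. Here the positions $0$ and $n+1$ count as real cards.

\begin{lemma} \label{weights} Let $\omega$ satisfy the two conditions above.
\begin{enumerate}
\item The sum of $w(\Gamma \cup \gamma)$ over paths $\gamma$ with a given position at a given time is at most $n^{o(1)}w(\Gamma)$.
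\item If a string meets $\Gamma$ or a wall at no more than $a$ times, the sum of $w(\Gamma \cup \gamma)$ over paths $\gamma$ with that string is at most $n^{o(1)}2^{a-t}w(\Gamma)$.
\item The sum of $w(\Gamma)/\Sigma(\Gamma)$ over systems with $j$ given strings is at most $n^{o(j)}2^{-jt}$.
\end{enumerate} \end{lemma}

\begin{proof} Part 1 holds because, given the words, the new card moves by doubly stochastic matrices.

For the other parts, reveal a block from left to right; for the last block go from right to left. Before conditioning on regularity, the chance that a $0$ is followed by a $0$ is $n_{00}/(n_{00}+n_{01}-e)$, where $n_{ab}$ are the remaining counts and $e \in \{0,1\}$. The same holds for $1$. Suppose that the revealed part extends to a regular word and that $\sqrt\ell$ letters remain. Then this chance is $p+O(\ell^{-1/4}\log^2n)$.

Now prescribe the letters at some sites, none within $\sqrt\ell$ of an interior cut. Consider a site at distance $d$ from the previous one, or from the start of the block. Use the estimate on the last $\min(d,\log^2n)$ letters up to it. The site then contributes a factor at most $\frac12(1+\rho^d)(1+o(1))$ to the probability that the block is regular and has the prescribed letters.

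Because of $\mathsf S$, a ghost receives a given letter with probability at most $\frac12+o(1)$ unless the step is bad. For a card at a bad step use the bound $1$. Multiplying over steps gives parts 2 and 3. \end{proof}

\section{Cancellation for Isolated Cards} \label{cancel}

The third condition on a good environment is the conclusion of Lemma \ref{ghost}.

\begin{lemma} \label{ghost} Except with probability smaller than any power of $n$, for all $x,y,s$ and $L \leq j \leq t-s$,
\[ |n(Q_{s+1}\cdots Q_{s+j})(x,y)-1| \leq n^{o(1)}2^{(L-j)/2}. \] \end{lemma}

\begin{proof} By a union bound we may fix $x$ and take $s=0$. Put $v_j=nQ_1\cdots Q_j(x,\cdot)-1$, extended with period $n$, and $\lambda_j=2^{(L-j)/2}$. We omit additive errors $n^Ce^{-\log^3n}$.

Let $j \leq L+2\sqrt{\log n}$. An endpoint in an interval $I$ leaves $n^{o(1)}(1+|I|2^{j-L})$ possible strings, each of probability at most $n^{o(1)}2^{-j}$. So for some $M=n^{o(1)}$ and all intervals $I$,
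\begin{equation} \label{apriori}
\Big(\sum_I(v_j\mathsf S)^2\Big)^{1/2} \leq M\big(\lambda_j^2+\lambda_j\sqrt{|I|}\big), \qquad \|v_j\|_\infty \leq M\lambda_j \ \mbox{ if } j \geq L .
\end{equation}
We extend the second bound, which implies the first, to larger $j$ by induction.

Suppose that $|\sum_Iv_{j-1}| \leq \alpha_{j-1}+\beta_{j-1}\sqrt{|I|}$ for all $I$. The same holds for $v=v_{j-1}\mathsf S$, since $\mathsf S$ sends the indicator of $I$ to a mixture of indicators of intervals of mean length $|I|$. The word $\xi$ of step $j$ is independent of $v$. By Azuma's inequality we may assume that
\[ \Big|\sum_{I'}v\,(\xi-\tfrac12)\Big| \leq \log^2n\,\Big(\sum_{I'}v^2\Big)^{1/2} \]
for all intervals $I' \subset [n]$, and likewise with $1$ in place of $v$.

The cards which land in $I$ come from an interval $I'$ with $\sqrt{|I'|} \leq \sqrt{2|I|}+C\log^2n$. They are those with a prescribed letter, which changes only where $I'$ wraps around the deck. The sum of $v$ over them is $\frac12\sum_{I'}v$ plus the error just bounded, and its conditional mean given $\omega$ is $\sum_Iv_j$. So with $\Lambda=C\log^4n$ we may take $\alpha_0=n$, $\beta_0=0$ and
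\[ \alpha_j=\tfrac12\alpha_{j-1}+\Lambda(\beta_{j-1}+M\lambda_j^2+M\lambda_j), \qquad \beta_j=2^{-1/2}\beta_{j-1}+\Lambda M\lambda_j . \]
As long as (\ref{apriori}) holds before time $j$, this gives
\begin{equation} \label{interval}
D_j:=\max_I|I|^{-1/2}\Big|\sum_Iv_j\Big| \leq (\log n)^CM\lambda_j \qquad (j \geq L).
\end{equation}

Next consider a single position $y$. Say it is filled at step $j$ by a given zero of a given block; the case of a one is the same.

Suppose that this zero has at least $\sqrt\ell/4$ zeros on each side in its block. Condition on the lengths of the runs of zeros. The runs of ones then form a uniform composition of some $N$ into $a+b$ parts, with $a$ parts before our zero. By regularity $a,b \geq c\sqrt\ell$ and $N \geq \frac32(a+b)$. The sum of the first $a$ parts has a log-concave law, with variance
\[ \frac{abN(N-a-b)}{(a+b)^2(a+b+1)} \geq c\sqrt\ell . \]
So the source of $y$ has a unimodal law with largest atom $O(\ell^{-1/4})$. Writing this law as a mixture of uniform laws on intervals gives $|v_j(y)| \leq C\ell^{-1/8}D_{j-1}$.

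Otherwise all possible sources of $y$ are within $\sqrt\ell$ of one end of the block. If this is an end of the deck, then $\mathsf S$ gives the same bound. If it is an interior cut, use $|v_j(y)| \leq |v_{j-1}(y')|$ for some possible source $y'$, and repeat the argument. Each repetition is a bad step of one orbit. Hence
\[ \|v_j\|_\infty \leq C\ell^{-1/8}\max\{D_{j-i}: 1 \leq i \leq \sqrt{\log n}+1\}. \]
By (\ref{interval}) and the choice of $\ell$, this is at most $M\lambda_j$. \end{proof}

The {\it gap} of a card in a system is the number of hidden places which lie in none of the windows at which it meets another card or a wall. Let $\gap(\Gamma)$ be the sum of the gaps. For $x,y \in [n]^k$ put
\[ R_k(x,y)=\sum_{\Gamma:\,x \to y}w(\Gamma)2^{-\gap(\Gamma)/2}. \]
Let $P_\omega^{(k)}(x,y)$ be the probability that $t$ shuffles take the cards at the distinct positions $x$ to $y$.

\begin{lemma} \label{expand} For good $\omega$ and $v \in W_k$, $\ |vP_\omega^{(k)}| \leq n^{o(k)}|v|R_k$ pointwise. \end{lemma}

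\begin{proof} Divide time into $O(\sqrt L)$ periods of at most $\sqrt L$ steps. For $B \subset [k]$, let $P_m^B$ be the kernel of period $m$ when the cards in $B$ are real and the others are ghosts. Put
\[ V_m^B=\sum_{B' \subset B}(-1)^{|B \setminus B'|}P_m^{B'}, \qquad \mbox{so that} \qquad P_m^{[k]}=\sum_BV_m^B . \]
The cards outside $B$ are independent ghosts in $V_m^B$. If a card of $B$ meets no other card of $B$ and no wall during the period, its two types cancel. So we may delete all such paths from $V_m^B$.

By Lemma \ref{ghost} there is $L'=L+o(L)$ such that the error in that lemma is at most $\frac12$ for $j \geq L'$. Expand $vP_1^{[k]}P_2^{[k]}\cdots$ one factor at a time, starting from the last. The vector formed by $v$ and the factors not yet expanded lies in $W_k$. It is therefore killed by the operator $J_i$ which averages coordinate $i$. Whenever $i$ has been outside the chosen sets $B$ for the $L'$ most recently expanded steps, insert the factor $1-J_i$. This does not change the sum.

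In each resulting term, a maximal stretch of $j \geq L'$ steps with $i$ outside the sets $B$ carries a product $Q$ of ghost matrices minus the constant matrix $1/n$. Entrywise this difference is at most $n^{o(1)}2^{(L-j)/2}Q$ in absolute value. After this bound the term is again a sum over systems. If a card in such a system goes $j$ steps without meeting another card or a wall, it is outside the sets $B$ for at least $j-2\sqrt L$ consecutive ones. So we have gained $n^{o(k)}2^{-\gap(\Gamma)/2}$. Finally, there are only $n^{o(k)}$ choices of the sets $B,B'$. \end{proof}

\section{Counting Meetings} \label{counting}

Put $u=\min(\frac12,\log_2(1/p))$, so that $2p \leq 2^{1-u}$. In this section and the next we assume that
\begin{equation} \label{time}
ut \geq (1+\epsilon)L
\end{equation}
for a fixed $\epsilon \in (0,1)$. In this section $\omega$ is good and $k \leq n^{1-\delta}$, where $\delta>0$ is any fixed number.

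View $R_j$ as a function of $j$ points $z_i=(x_i,y_i)$ of $[n]^2$. For a nonnegative such function $R$ and $S \subset [j]$ put
\[ \|R\|_S=\sum_{z_{S^c}}\Big((kn)^{|S|}\sum_{z_S}R(z)^2\Big)^{1/2}. \]
Let $[R]$ be the infimum of $\sum_a\|R^a\|_{S_a}$ over all choices with $R \leq \sum_aR^a$ after symmetrization in the $j$ points. Then $[R \otimes R'] \leq [R][R']$, and $[R] \leq \sum R$. For $j=k$, Cauchy--Schwarz gives
\begin{equation} \label{dual}
\sum_zR(z)|\widehat H_k(z)| \leq [R]\,\|\widehat H_k\|_* .
\end{equation}
Join two cards of a system if they ever meet, and speak of the {\it components} of this graph. Weights multiply and gaps add over components.

We first describe how to count systems with a bounded number $j$ of cards. There are $n^{o(1)}$ possibilities for the sets of meeting times, and we fix one. Order the cards. Let $T_i$ be the set of times at which card $i$ meets an earlier card or a wall. Let $a_i=|T_i|$, let $U_i$ be the union of the windows at these times, and let $h_i$ be the number of hidden places in $U_i$. Then:

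\begin{quote} $(\ast)$ Given the earlier strings, the digits of card $i$ in $U_i$ have $n^{o(1)}$ possible values. Also $\Sigma(\Gamma) \leq \prod_i(2p)^{a_i}$, so each tuple of strings has total weight at most $n^{o(1)}\prod_i2^{-t}(2p)^{a_i}$. \end{quote}

The first statement holds because $U_i$ is a union of boundedly many windows. The second is part 3 of Lemma \ref{weights}. The point $L+s(t-L)/t$ lies in both $[s,s+L]$ and $[L,t]$. Hence $h_i \geq a_i(t-L)/t-O(1)$, and (\ref{time}) gives
\begin{equation} \label{hid}
(2p)^{a_i}2^{-h_i} \leq C2^{-ch_i}.
\end{equation}

\begin{lemma} \label{two} For $k=1,2$ and tuples $x,y$ with distinct entries, $P_\omega^{(k)}(x,y)=n^{-k}(1+O(n^{-c}))$. \end{lemma}

\begin{proof} With the endpoints fixed, $(\ast)$ and (\ref{hid}) give card $i$ a factor $n^{-1+o(1)}2^{-ch_i}$. The last card has gap $t-L-h_k$. So $R_k \leq n^{-k-c}$ everywhere.

Apply Lemma \ref{expand} to $v=\bigotimes_i(\delta_{x_i}-\delta_{x_i'})$ and average over $x'$. For $k=1$ the claim follows from double stochasticity. For $k=2$, summing $P_\omega^{(2)}$ over one starting point gives $P_\omega^{(1)}$. So $P_\omega^{(2)}=n^{-2}(1+O(n^{-c}))+O(n^{-1}\max P_\omega^{(2)})$, which suffices. \end{proof}

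\begin{lemma} \label{small} For fixed $j$, the part $R$ of $R_j$ coming from connected systems has $[R] \leq kn^{-\epsilon+o(1)}$. \end{lemma}

\begin{proof} Fix the meeting times and omit factors $n^{o(1)}$. A single card which meets no wall has $R \leq n^{-1}2^{(L-t)/2}$, so $[R]^2 \leq kn^22^{-t} \leq kn^{-2\epsilon}$.

Next take two cards which meet no wall. Both have gap $t-L-h_2$, and $|U_2| \geq L+a_2-1$. So $\sum R \leq np^{a_2}$ and $\max R \leq n^{-1}2^{-t}(2p)^{a_2}$. Therefore
\[ [R]^2 \leq k^2n^22^{-t}(2p^2)^{a_2} \leq k^2n^22^{-2ut} \leq k^2n^{-2\epsilon}. \]

In the remaining cases every card has a first and a last meeting time $f \leq l$. Call $v=l-f$ its {\it span}. Its gap consists of an outer part $e=(f-L)_++(t-l-L)_+$ and an inner part. Bound $R$ by giving the weight in $(\ast)$ to every tuple of strings having at least the prescribed meetings. Let $M$ be the total of these weights, times the factors for the inner gaps.

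In this bound the digits of a card before its first meeting window and after its last are free. So, given all other digits, its point $z$ is uniform on $2^{t-v-e}$ values. Such a uniform measure has norm $1$ when the card is left out of $S$, and norm $(kn2^{v+e-t})^{1/2}$ when it is put in $S$. With the factor $2^{-e/2}$, the smaller norm is at most
\[ (kn2^{v-t})^u \leq (k/n)^{1/2}n^{-\epsilon}2^{uv}. \]
It is therefore enough to find an ordering for which
\begin{equation} \label{goal}
M \leq n^{1/2}2^{-uv_i} \mbox{ for one card,} \qquad \mbox{or} \qquad M \leq n2^{-u(v_i+v_{i'})} \mbox{ for two cards.}
\end{equation}

We use orderings in which each card after the first meets an earlier one. By $(\ast)$, a card with $T_i=\emptyset$ contributes a factor $n$ to $M$. Any other card contributes $\prod2^{1-u-\min(g,L)}$, where $g$ runs over the differences of consecutive elements of $T_i$. A difference $g \leq L$ gives at most $2^{-ug}$, and a larger one gives at most $C/n$. For the last card a larger difference also gives an inner gap $g-L$, so that card always contributes at most $2^{-uv}$.

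If some card meets a wall, put it first, and the first case of (\ref{goal}) holds. That case also holds if a card other than the last has a difference exceeding $L$. So we may assume that there are no walls and that $M \leq n\prod_{i>1}2^{-u\,\mathrm{diam}(T_i)}$.

Suppose that a spanning tree has leaves $i,i'$ such that removing $i$ does not change the span of $i'$. Ending the ordering with $i',i$ then gives (\ref{goal}). This applies if the two leaves are not adjacent in the graph. In a depth first search tree, the leaves other than the root are never adjacent. So we may assume that this tree is a path with adjacent ends, which gives a Hamiltonian cycle.

If the cycle has a chord, take $i'$ strictly on one side of it. Then $i$ may be either neighbor of $i'$ on the cycle, or a vertex strictly on the other side. At most two of these three choices change the span of $i'$.

So let the graph be a cycle, and let $[f_e,l_e]$ be the convex hull of the meeting times of an edge $e$. For a triangle, start with the two ends of an edge which has neither the smallest $l_e$ nor the largest $f_e$, breaking ties arbitrarily. Then $\sum\mathrm{diam}(T_i)$ is the sum of the two largest $l_e$ minus the sum of the two smallest $f_e$. This equals the sum of the two smallest spans.

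For a longer cycle, let $d_i$ be the distance between the two intervals at vertex $i$. Order the cards around the cycle, ending at a vertex $i$ which maximizes $d_i$. If $d_i>L$, card $i$ contributes at most $Cn^{-1/2}2^{-uv_i}$, and the first case of (\ref{goal}) holds. Otherwise it contributes at most $C2^{-u(v_i+d_i)}$, since $u \leq \frac12$. Take $i'$ not adjacent to $i$. Its span is at most $d_i$ plus the lengths of its two intervals, and these lengths are among the other diameters. So the second case holds. \end{proof}

\begin{lemma} \label{large} There are constants $j_0,c$ with the following property. For $j_0 \leq m \leq k$, let $R$ be the part of $R_m$ coming from systems all of whose components have at least $j_0$ cards. Then $[R] \leq m!\,C^kn^{-cm}$. \end{lemma}

\begin{proof} Put $\kappa=m/n \leq n^{-\delta}$ and $\gamma=\epsilon/10$, so that $t \geq (2+20\gamma)L$. Choose constants
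\[ \delta,\gamma,\alpha_3=\tfrac12 \gg \alpha_2 \gg \alpha_1 \gg \alpha_0 \gg \beta \gg 1/D \gg \alpha \gg 1/J \gg 1/j_0 , \]
each small enough in terms of those before it. In the proof $C$ does not depend on them. The {\it mass} of a class of systems is $m^{-m}\sum w(\Gamma)$, and we attach one factor $1/m$ to each card. Factors $n^{o(m)}$ are omitted, so we may freely fix subsets of the cards. We use two devices.

{\it Completion.} Given the paths of some of the cards, the sum over the others contributes at most $n^{m/j_0}$. Indeed, choose a spanning forest rooted at the given cards and at no more than $m/j_0$ new roots. A new root contributes at most $n$. Any other card has $m$ choices of parent and must come within distance $12\ell$ of it. By part 1 of Lemma \ref{weights} it contributes at most $1$.

{\it Thinning.} Suppose that a system contains disjoint sets $P$ of cards, called pieces, with numbers $g_P \geq 0$ whose sum is at least $am$, where $a \leq 1$. For a family of pieces, let $\Sigma_\times$ be the product of $1+\rho^d$ over all steps and all pairs of real cards from different pieces of the family. If each piece is kept independently with probability $\vartheta$, then $\log_n\Sigma_\times$ has mean at most $C\vartheta^2m$. Taking $\vartheta=a/2C$ shows that some family has
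\begin{equation} \label{thin}
\Sigma_\times\prod_Pn^{-g_P} \leq n^{-a^2m/4C}.
\end{equation}
We then apply part 3 of Lemma \ref{weights} to this family and complete it. The factors of $\Sigma$ involving the positions $0$ and $n+1$ total at most $n^C$, which is harmless because $m \geq j_0$.

We split the systems into five cases, each excluding the earlier ones.

{\it Case 1: at least $\alpha m$ cards have gap exceeding $\gamma L$.} Completion and the gap factor give $n^{m/j_0-\alpha\gamma m/2}$.

A card with gap at most $\gamma L$ has $f \leq (1+\gamma)L$ and $l \geq t-(1+\gamma)L$. Call it {\it short} if its span is at most $(1+4\gamma)L$, and {\it long} otherwise. For a short card choose integers $0 \leq a \leq \min(f,L)$ and $0 \leq b<\min(t-l,L)$ with $a+b=\lceil(1+\gamma)L\rceil$. Its {\it key} consists of $a$ and its digits in $(a,L] \cup (t,t+L-b]$. A key is {\it heavy} if at least $n^{\gamma-\beta}$ short cards have it.

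{\it Case 2: at least $\alpha m$ short cards have keys which are not heavy.} Let $S$ be the set of these cards. Their first $a$ and last $b$ moves may be regarded as ghost moves. Fix everything else, and let these moves be arbitrary. The points $z_i$, $i \in S$, are then independent, with probability laws $\nu_i \leq n^{-1-\gamma+o(1)}$. A point in the support of $\nu_i$ determines the original key of card $i$ up to $n^{o(1)}$ possibilities. So $\sum_i\nu_i \leq n^{-1-\beta+o(1)}$. The symmetrization of $\bigotimes\nu_i$ is at most $(\max\sum_i\nu_i)^{|S|}/|S|!$, and hence $[\bigotimes\nu_i]^2 \leq e^kn^{-\beta|S|}$. All meetings lie in the parts which were fixed, so by completion these parts have mass at most $n^{m/j_0}$. This settles Case 2.

Call two strings {\it glued} if they meet at $\alpha L$ or more times.

{\it Case 3: there are $\alpha m$ disjoint glued pairs of cards.} Extend them to a spanning forest. Remove at most $2m/J$ cards, called anchors, so that the remaining subtrees have at most $J$ cards each. These are the pieces, and each of them meets an anchor. Let $g_P$ be $u\alpha$ times the number of the given pairs inside $P$. Then $\sum g_P \geq u\alpha^2m/2$, and we thin.

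Listing the strings of the anchors costs $n^{Cm/J}$. Choosing the pieces of the thinned family and an anchor for each costs $m$ per card, which cancels the factors $1/m$. Apply $(\ast)$ to each piece, with its anchor as an earlier string. Card $i$ contributes $n2^{-|U_i|}(2p)^{a_i} \leq C2^{-ua_i}$, so the piece contributes at most $n^{-g_P}$. By (\ref{thin}) and completion the mass is at most $n^{-cm}$.

For the last two cases, divide the integers modulo $2^L$ into {\it cells} of length $2^{\lceil2\beta L\rceil}$. Look at the times which are multiples of $\lfloor\beta L\rfloor$. At such a time a cell is {\it full} if it contains the values $Z$ of at least $D$ cards. A card is {\it crowded} if at one of these times it is in or next to a full cell. Listing the full cells costs $n^{Cm/\beta D}$, and listing the heavy keys costs $n^{o(m)}$. We fix both lists. A crowded card must then pass through one of $mn^{2\beta+o(1)}$ points of space-time.

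By (\ref{back}), an uncrowded card meets at most $CD/\beta$ cards, and any card or wall meets at most $CD/\beta$ uncrowded cards. Call a card {\it exceptional} if it is of the kind counted in Case 1 or 2, or belongs to a fixed maximal family of disjoint glued pairs, or is uncrowded and glued to a card or a wall. There are at most $CD\alpha m/\beta \leq \beta m$ exceptional cards. Call the others {\it ordinary}. No two ordinary cards are glued. An uncrowded ordinary card has at most $\beta L$ meeting times.

Given at most $m+2$ {\it known} strings, a uniformly random string has each of the following properties with probability at most $\kappa^\sigma n^{\beta+o(1)}$. We call $\sigma$ the {\it score} of the property.
\begin{enumerate}
\item It has a heavy key, or it meets a known string: $\sigma=1$.
\item It meets known strings at two times at least $L$ apart: $\sigma=2$.
\item It meets one known string in windows covering $\sigma L$ places, where $\sigma=1+\gamma$ or $2+\gamma$.
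\item It has a heavy key, and meets known strings at a time $\leq t-L$ and at a time $\geq L$: $\sigma=3/2$.
\end{enumerate}
The last bound is the Loomis--Whitney inequality, applied to the first $L$ digits, the hidden digits and the last $L$ digits.

{\it Case 4: there are $N \geq \alpha_0m$ uncrowded ordinary cards.} Put the exceptional cards first, then the crowded ones, and then these $N$ cards in random order. Give each of the $N$ its best score, with the walls and the earlier cards known. We claim that its mean score is at least $1+\gamma/6$.

A short card has a heavy key, and with probability at least $1/3$ its partners at times $f$ and $l$ are both known. This proves the claim for short cards.

A long card has a meeting at a time $s \in [f+\gamma L,l-\gamma L]$. Let $i_1,i_2,i_3$ be partners at times $f,s,l$. The score is at least the number of known strings in the list $i_1,i_3$. This has mean at least $1$, and mean at least $3/2$ unless both are among the $N$ cards. Suppose that both are. If $i_2$ differs from both, then with probability at least $1/12$ only $i_2$ is known, which adds $1$. If $i_2$ equals just one of them, then with probability $1/6$ only that one is known, which adds $\gamma$. If all three are equal, then $\gamma$ is added with probability $1/2$. This proves the claim.

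Scores are bounded, so the total score is at least $(1+\gamma/12)N$ with probability bounded below. By relabeling, at the cost of a constant factor we may assume this for a fixed order. Sum over the cards in that order. An exceptional card contributes at most $n$. A crowded card contributes at most $n^{2\beta}$, by part 1 of Lemma \ref{weights}. A card with score $\sigma$ contributes at most $\kappa^{\sigma-1}n^{2\beta}$, by part 2. The mass is at most $n^{C\beta m}\kappa^{\gamma\alpha_0m/12} \leq n^{-cm}$.

{\it Case 5: all other systems.} Declare the cards which are not both ordinary and crowded to be anchors. There are at most $2\alpha_0m$ of them. For every other card $i$, let $P_i$ consist of $i$ and one partner at each of the times $f,l$, leaving out anchors and walls. Take a maximal disjoint family of the $P_i$. If it has fewer than $\alpha_1m$ members, make all its cards anchors, so that each remaining $P_i$ loses a card. Repeat with $\alpha_2$. If this also fails, the remaining $P_i$ are singletons. So for some $j \leq 3$ we obtain at least $\alpha_jm$ disjoint pieces and at most $4\alpha_{j-1}m$ anchors.

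Thin with $g_P=\delta/3$. List the anchors, at a cost $n^{C\alpha_{j-1}m}$. Then choose the strings of the partners in the thinned family, each contributing $n^{2\beta}$ since it is crowded. Finally choose the strings of the central cards $i$. Each has score at least $3/2$, and so contributes $\kappa^{1/2}n^\beta$. The factors of $\Sigma$ inside a piece total at most $n^{4\alpha}$, since no two of its cards are glued. Thus a piece contributes at most $n^{-\delta/3}$. By (\ref{thin}) and completion the mass is at most $n^{-cm}$. \end{proof}

\begin{cor} \label{low} For good $\omega$, $1 \leq k \leq n^{1-\delta}$ and any $H$, $\ |E_\omega H^{=k}| \leq n^{-ck}\|\widehat H_k\|_*$. \end{cor}

\begin{proof} The left side is $\frac1{k!}|\sum_{x,y}\widehat H_k(x,y)P_\omega^{(k)}(x,y)|$. By Lemma \ref{expand} and (\ref{dual}) it is at most $n^{o(k)}[R_k]\|\widehat H_k\|_*/k!$. Consider systems with $m$ cards in components of size at least $j_0$, and with $N$ smaller components, so that $N \geq (k-m)/j_0$. By Lemmas \ref{small} and \ref{large}, they contribute at most $C^kn^{-cm}(j_0kn^{-\epsilon+o(1)})^N/N!$ to $[R_k]/k!$. Since $k^N/N! \leq e^k$, the result follows. \end{proof}

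\section{Transposing Two Cards} \label{cavity}

The argument of this section is in the spirit of the cavity method, and of the second moment method for directed polymers \cite{Bol}.

\begin{lemma} \label{infl} Let $f$ be the density of the deck after $t$ shuffles. Under (\ref{time}), the average of $E|f(\pi\tau)-f(\pi)|$ over transpositions $\tau$ is at most $n^{-c}$. \end{lemma}

\begin{proof} Shuffle a deck of $n-2$ cards. It has $n-1$ slots in which an extra card can be placed. An extra card with a given letter moves to a definite new slot. Inserting its letter multiplies the probability of the word by $p$ or $(1-p)^2/p$, or in an end slot by $p$ or $1-p$. This {\it insertion factor} is at most $p$.

Let $B_s(a,b)$ be the sum of the insertion factors of the letters which lead from slot $a$ to slot $b$ at step $s$. Put $B=B_1\cdots B_t$. The $B_s$ are independent, and $EB_s$ is the transition matrix of one card in a deck of $n-1$.

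A history of the small deck together with two extra cards is a history of an $n$ card deck with two marked cards. (If they start in one slot, fix their order.) Define its {\it product weight} as the probability of the small history times the insertion factors of both cards, each computed without the other.

Compare this with the true probability, one step at a time. The ratio is $1$ if the cards are in different slots. It is at most $1$ if they share a slot and a letter, since the true factor of the second card is then $p$. It is at most $C$ if they share a slot and get different letters. In a good environment the last event happens boundedly often. So the product weight of any event is at most $C$ times its true probability, plus $O(n^{-10})$.

Let $t_0=\lfloor\epsilon L/4\rfloor$, and let $B',B''$ be the products of the first and of the last $t_0$ matrices. Let $B^0=B'JB''$, where $J$ has all entries $1/(n-1)$. Then $B^0$ has rank one. Write $\|\cdot\|$ for the Hilbert--Schmidt norm. The comparison and double stochasticity give
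\[ E\|B^0\|^2=(n-1)^{-2}\,E\|B'\mathbf 1\|^2\,E\|\mathbf 1^TB''\|^2 \leq C . \]
The middle $t-2t_0$ steps satisfy (\ref{time}) with $\epsilon/2$. So Lemma \ref{two} for one card gives $E\langle B,B^0\rangle=(1+O(n^{-c}))E\|B^0\|^2$.

Now $E\|B\|^2$ is the product weight of the pairs which share their first and last slots. Those which share no slot during $[t_0,t-t_0]$ contribute at most $(1+O(n^{-c}))E\|B^0\|^2$, by Lemma \ref{two} for two cards. For the others, use the comparison and $(\ast)$. Here $|U_2|=2L+h_2$ and $h_2 \geq t_0$. By (\ref{hid}) they contribute at most
\[ n^{2+o(1)}2^{-2L-h_2}(2p)^{a_2} \leq n^{o(1)}2^{-ct_0}. \]
Hence $E\|B-B^0\|^2 \leq n^{-c}$.

A permutation $\pi$ with two marked cards, not adjacent at the start or at the end, is determined by the permutation of the other cards, the initial slots $a,a'$ and the final slots $b,b'$. Transposing the marked cards exchanges $b$ and $b'$. Any history has at most $n(t+1)$ pairs which are ever adjacent, and for the other pairs the product weight is the true probability. So the average in the lemma is at most
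\[ \frac{Ct}{n}+\frac{C}{n^2}E\sum_{a,a',b,b'}|B(a,b)B(a',b')-B(a,b')B(a',b)| . \]
The summands vanish for $B^0$. By Cauchy--Schwarz the second term is at most $CE[\|B-B^0\|(\|B\|+\|B^0\|)] \leq n^{-c}$. \end{proof}

\section{Convergence Rates of Clumpy Shuffles} \label{rates}

\begin{theorem} \label{upper} Fix $1/2 \leq p<1$ and $\epsilon>0$. If $t \geq (1+\epsilon)\max(\log_{1/p}n,2\log_2n)$, then $d_n(t) \to 0$. \end{theorem}

\begin{proof} Since $d_n$ is decreasing, we may assume that $t=O(\log n)$ and, after reducing $\epsilon$, that (\ref{time}) holds. Let $f$ be the density of the deck, given that $\omega$ is good and all blocks are regular. This conditioning changes the law by less than any power of $n$. So by Lemma \ref{infl} the first hypothesis of Theorem \ref{crit} holds for some $\delta>0$.

Let $H$ be global of degree at most $2K$. Corollary \ref{low}, used with $\delta/2$, and Lemma \ref{coef} give
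\[ |E[fH]-E[H]| \leq \sum_{k \geq 1}n^{-ck}(\log n)^{Ck} \to 0 . \]
This is the second hypothesis. \end{proof}

For the second bound below we count rising adjacent pairs, as is done for independent letters in \cite{BD} and \cite{La}.

\begin{theorem} \label{lower} Fix $1/2 \leq p<1$ and $\epsilon>0$. If $t \leq (1-\epsilon)\max(\log_{1/p}n,\ \log_2n+\frac12\log_{1/p}n)$, then $d_n(t) \to 1$. \end{theorem}

\begin{proof} Call two cards {\it unsplit} if they have received the same letters so far. In each step, the $n-1$ adjacent pairs receive equal letters independently with probability $p$. So the number of initially adjacent pairs which remain unsplit, and hence adjacent, is binomial$(n-1,p^t)$. In a uniform deck the mean number of such adjacencies is bounded. This proves the bound $\log_{1/p}n$, which is the larger one when $p \geq 1/\sqrt2$. The case $p=1/2$ is \cite{BD}.

So let $\nu=\log_2(1/p) \in (\frac12,1)$. By monotonicity assume that $t \geq L$. Put $D=n^{1-\eta}$ and $A=np^tD^\nu$, with $\eta>0$ so small that $A \geq n^{1/2+\eta}$. Let $F(y,y')$ be $\pm1$ if $y' \equiv y\pm1$ modulo $n$, and $0$ otherwise. Consider
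\[ X=\sum_{0<x'-x \leq D}F(\pi x,\pi x'). \]
Under the uniform distribution $X$ has mean $0$ and variance $O(n)$. Given $\omega$, changing the word in one block moves at most $2\ell$ cards, and changes $X$ by $O(\ell)$. So $X$ has $P_\omega$-variance at most $n^{1+o(1)}$, by the Efron--Stein inequality. It suffices to show that $E_\omega X \geq cA$ with probability tending to $1$.

After $s_1=\lfloor\log_2D\rfloor-3$ steps, the deck consists of at most $D/8$ increasing runs of mutually unsplit cards. Each run has at most $n/D$ jumps exceeding $D$. So at least $n/2$ of the pairs counted in $X$ are adjacent and unsplit. With high probability at least $np^{t-s_1}/4 \geq cA$ of them stay so. Unsplit pairs keep their order, so their total contribution to $X$ is at least $cA$.

Let $N_s$ be the number of pairs counted in $X$ which are unsplit at time $s$. For good $\omega$ the cards of such a pair are within $C(D2^{-s}+\ell)$ of each other. So $N_s \leq n^{1+o(1)}D2^{-s}$ for $s \leq s_1$. Any pair survives a step with probability at most $p$. By Markov's inequality, with high probability
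\begin{equation} \label{unsplit}
\sum_{s \leq t}p^{-s}E_\omega N_s \leq n^{1+o(1)}D .
\end{equation}

A pair which splits at step $s$ is then at circular distance at least $n/4$. Let $h(x,x')$ be the $P_\omega$-mean of $F$ after the remaining $T=t-s$ steps. Since $F$ is antisymmetric and lies in $W_2$, so does $h$, and $zh=\frac{n}{n-2}h$. Apply (\ref{z}) and Lemma \ref{expand} to these $T$ steps. They bound $|h(x,x')|$ by $n^{o(1)}$ times a sum of four averages of $R_2|F|$, in which each of $x,x'$ is either kept or replaced by a random point.

Systems which meet a wall have total weight $n^{o(1)}$ in $R_2|F|$, summed over all starting pairs, by part 1 of Lemma \ref{weights}. So they affect $E_\omega X$ by $n^{o(1)}$.

In the other systems the two cards meet at the end and have the same gap. Their gap factor cancels the number of choices for the free digits of the second card. So $(\ast)$ bounds their contribution by $n^{o(1)}2^{-T}(2p)^{a_2}$. If the cards start at circular distance $d$, then $a_2 \leq T-\log_2d+o(L)$ by (\ref{back}), and the bound becomes $n^{o(1)}p^Td^{\nu-1}$. Each of the four averages of $d^{\nu-1}$ is $O(n^{\nu-1})$. By (\ref{unsplit}), the split pairs contribute at most
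\[ n^{o(1)}\big(1+Dn^\nu p^t\big)=n^{o(1)}\big(1+An^{-\eta(1-\nu)}\big)=o(A) \]
in absolute value. \end{proof}

\begin{cor} For $1/2 \leq p<1$, the clumpy shuffle has a total variation cutoff at $\log_{1/p}n$ if and only if $p \geq 1/\sqrt2$. \end{cor}

\begin{proof} If $p \geq 1/\sqrt2$, the bounds of Theorems \ref{upper} and \ref{lower} both equal $\log_{1/p}n$. If $p<1/\sqrt2$, the bound of Theorem \ref{lower} exceeds $\log_{1/p}n$ by a constant factor. \end{proof}

We remark that after the time in Theorem \ref{upper}, the cycle structure and the RSK shape have the same joint limit behavior as for a uniform permutation. Presumably both get there sooner. For $1/2<p<1/\sqrt2$ we expect a cutoff at the lower bound $\log_2n+\frac12\log_{1/p}n$. This value is correct at both ends of the interval, by \cite{BD} and Theorem \ref{upper}.

\begin{thebibliography}{FKLM}

\bibitem[ALWZ]{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the sunflower lemma, {\it Ann. of Math.} {\bf 194} (2021).

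\bibitem[BD]{BD} D. Bayer and P. Diaconis, Trailing the dovetail shuffle to its lair, {\it Ann. Appl. Probab.} {\bf 2} (1992).

\bibitem[Bol]{Bol} E. Bolthausen, A note on the diffusion of directed polymers in a random environment, {\it Comm. Math. Phys.} {\bf 123} (1989).

\bibitem[Bon]{Bon} A. Bonami, \'Etude des coefficients de Fourier des fonctions de $L^p(G)$, {\it Ann. Inst. Fourier} {\bf 20} (1970).

\bibitem[D]{D} P. Diaconis, Mathematical developments from the analysis of riffle shuffling, in {\it Groups, Combinatorics and Geometry (Durham, 2001)}, World Scientific, 2003.

\bibitem[FKLM]{FKLM} Y. Filmus, G. Kindler, N. Lifshitz and D. Minzer, Hypercontractivity on the symmetric group, arXiv:2009.05503.

\bibitem[F]{F} J. Fulman, Applications of symmetric functions to cycle and increasing subsequence structure after shuffles, arXiv:math/0102176.

\bibitem[H+]{HK} J.-T. Hsieh, D. Kane, P. Kothari, J. Li, S. Mohanty and S. Tiegel, Rigorous implications of the low-degree heuristic, arXiv:2601.05850.

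\bibitem[Ji]{Ji} Y. Jiang, Adhesive riffle shuffles: one-parameter models and mixing bounds, arXiv:2611.02092.

\bibitem[JM]{JM} J. Jonasson and B. Morris, Rapid mixing of dealer shuffles and clumpy shuffles, {\it Electron. Commun. Probab.} {\bf 20} (2015).

\bibitem[KL]{KL} P. Keevash and N. Lifshitz, Sharp hypercontractivity for symmetric groups and its applications, arXiv:2307.15030.

\bibitem[La]{La} S. Lalley, On the rate of mixing for $p$-shuffles, {\it Ann. Appl. Probab.} {\bf 10} (2000).

\bibitem[LW]{LW} L. Loomis and H. Whitney, An inequality related to the isoperimetric inequality, {\it Bull. Amer. Math. Soc.} {\bf 55} (1949).

\bibitem[OO]{OO} A. Okounkov and G. Olshanski, Shifted Schur functions, {\it St. Petersburg Math. J.} {\bf 9} (1998).

\bibitem[O]{O} OpenAI, Optimal-order mixing of the Thorp shuffle, preprint, github.com/openai/math, 2026.

\bibitem[Se]{Se} M. Sellke, Cutoff for the asymmetric riffle shuffle, {\it Ann. Probab.} {\bf 50} (2022).

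\bibitem[SSW]{SSW} M. Sellke, J. Shi and J. Wang, Universality of cutoff for riffle shuffling, arXiv:2510.22783.

\bibitem[Sh]{Sh} A. Sherstov, Making polynomials robust to noise, {\it Theory of Computing} {\bf 9} (2013).

\bibitem[St]{St} E. Stein, {\it Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
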